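# Holomorphic linear differential equations are solvable in distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nonzero differential operator $P=\sum a_\alpha(z)\partial_z^\alpha$ with holomorphic coefficients is locally solvable in distributions, in every dimension and with no assumption on its characteristics. We also prove semiglobal solvability and a Runge theorem on Stein manifolds, and show that every nonzero element of the Weyl algebra $A_n(\mathbb C)$ is surjective on $\mathcal S'(\mathbb C^n)$. As a consequence, on a complex surface, Kashiwara's Hermitian duality functor is exact and faithful on all coherent $\mathcal D$-modules, holonomic or not. Likewise, $\mathcal S'(\mathbb C^2)$ is an injective cogenerator over $A_2(\mathbb C)$.

## 1. Introduction

Let $X$ be a complex manifold of dimension $n$. Write $\mathcal D_X$ for the sheaf of holomorphic differential operators and $\mathfrak{Db}_X$ for the sheaf of distributions on the underlying real manifold. Locally, a *holomorphic operator* has the form
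$$P=\sum_{|\alpha|\le m}a_\alpha(z)\partial^\alpha,\qquad \partial_j=\partial/\partial z_j,$$
with holomorphic $a_\alpha$. Those with polynomial coefficients form the Weyl algebra $A_n$.

Kashiwara's *Hermitian duality functor* is
$$C_X(\mathcal M)=\mathcal Hom_{\mathcal D_X}(\mathcal M,\mathfrak{Db}_X).$$
It takes values in modules over the antiholomorphic operators $\mathcal D_{\overline X}$. Its theory rests on the vanishing of the higher sheaves $\mathcal Ext^j(\mathcal M,\mathfrak{Db}_X)$. This vanishing says that the system $\mathcal M$ is solvable in distributions whenever the algebraic compatibility conditions hold.

### Known results

The best general result concerns holonomic modules.

**Theorem K.** *If $\mathcal M$ is holonomic, then $\mathcal Ext^j_{\mathcal D_X}(\mathcal M,\mathfrak{Db}_X)=0$ for $j>0$, and $C_X(\mathcal M)$ is a holonomic $\mathcal D_{\overline X}$-module.*

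Kashiwara [K1] proved this for regular holonomic modules and conjectured it for all holonomic modules. The conjecture was proved by Sabbah and Mochizuki ([Sa1, §II.3], [Mo, §4.4], [Sa2, §12.6]), using the resolution of turning points due to Kedlaya and Mochizuki. Monteiro Fernandes and Sabbah [MS] extended the regular case to holomorphic families over a curve.

Two classical families of non-holonomic systems are also known to be solvable. Both come from commutative rings.

* For constant coefficients there are the Malgrange–Ehrenpreis theorem [Ma1] and the fundamental principle of Ehrenpreis and Palamodov [E, P].
* For operators of order zero there are the division theorems of Schwartz [Sc], Hörmander [H2], Łojasiewicz and Malgrange [Ma2].

With real-analytic coefficients, even a single equation can be unsolvable [L]. The solvability theory of Nirenberg–Treves and Beals–Fefferman [NT, BF] requires the operator to be of principal type.

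### New results

For holomorphic operators, none of these restrictions is needed.

**Theorem A.** *Let $P\ne0$ be a holomorphic operator of order $m$ on a connected complex manifold $X$.*

**(a)** *Suppose $X\subset\mathbb C^n$ is open and contained in $\{\max_j|z_j|<R\}$. Let $|\alpha|=m$. For every $g\in L^2(X)$ there is $h\in L^2(X)$ with*
$$Ph=a_\alpha g,\qquad \|h\|\le \frac{(2R)^m}{\alpha!}\,\|g\|.$$

**(b)** *Suppose $X$ is Stein and $U\Subset X$ is open. For every distribution $f$ on $X$, the equation $Ph=f$ has a distribution solution on $U$. In particular, on any $X$, the operator $P$ is surjective on every stalk of $\mathfrak{Db}_X$.*

**(c)** *If $P\in A_n$, then $P\,\mathcal S'(\mathbb C^n)=\mathcal S'(\mathbb C^n)$.*

**(d)** *Suppose $X$ is Stein and $L\subset X$ is compact and $\mathcal O(X)$-convex. Every $L^2$ solution of $Ph=0$ near $L$ is a limit in $L^2(L)$ of solutions in $L^2_{\rm loc}(X)$. If the principal symbol of $P$ is not identically zero on any cotangent fibre, then $Ph=f$ has a solution $h\in L^2_{\rm loc}(X)$ for every $f\in L^2_{\rm loc}(X)$.*

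*Parts* (b) *and* (c) *also hold for every matrix $P$ without compatibility conditions, meaning that no nonzero row $B$ of operators satisfies $BP=0$.*

The constant in (a) does not depend on the coefficients of $P$. Characteristics of any multiplicity and arbitrary lower-order terms are allowed. For example,
$$(\partial_1+z_2\partial_3)^2+(\partial_2-z_1\partial_3)^2+c\,\partial_3$$
is locally solvable on $\mathbb C^3$ for every $c\in\mathbb C$. The same expression on $\mathbb R^3$ is unsolvable for infinitely many $c$ (see [FS]).

**Theorem B.** *Let $(D,\mathcal Y)$ be either $(\mathcal D_{X,x},\mathfrak{Db}_{X,x})$ with $\dim X=n$, or $(A_n,\mathcal S'(\mathbb C^n))$.*

**(a)** *For every finitely generated left $D$-module $M$,*
$$\operatorname{Ext}^j_D(M,\mathcal Y)=0\qquad\text{for all } j\ge\max\bigl(1,\ \min(\operatorname{pd}M,\ n-1)\bigr),$$
*where $\operatorname{pd}$ denotes projective dimension.*

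**(b)** *If $n=2$, then $\mathcal Y$ is an injective $D$-module. On any complex surface, $C_X$ is exact and faithful on all coherent $\mathcal D_X$-modules. Moreover, $\mathcal S'(\mathbb C^2)$ is an injective cogenerator over $A_2$.*

Part (b) is a fundamental principle for variable coefficients. In the tempered case it reads as follows.

**Corollary C.** *Let $P$ be any matrix over $A_2$.*

1. *For tempered $f$, the system $Ph=f$ has a tempered solution if and only if $Bf=0$ for every row $B$ over $A_2$ with $BP=0$.*
2. *A row $q$ over $A_2$ annihilates every tempered solution of $Ph=0$ if and only if $q$ is a left linear combination of the rows of $P$.*

To my knowledge these results are new for $n\ge2$. I expect $\mathcal Y$ to be injective in every dimension, but I do not prove this. General overdetermined systems in dimension $n\ge3$ remain open.

The starting point is that a holomorphic operator commutes with its formal adjoint. This fact is familiar for unitary representations of complex groups, where it lies behind Vogan's theorem that their annihilators are completely prime [V]. Here it gives a variable-coefficient version of Hörmander's inequality $\|P^{(\alpha)}u\|\le C\|Pu\|$ from [H1]. The proof of Theorem A does not use Theorem K.

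## 2. The basic inequality

Let $K_X$ be the canonical bundle, and let $\mathcal T(X)$ be the space of its smooth compactly supported sections. It has a natural $L^2$ norm: in a chart, for $u=\varphi\,dz_1\wedge\dots\wedge dz_n$, one has $\|u\|^2=\int|\varphi|^2d\lambda$. On open subsets of $\mathbb C^n$ we identify $u$ with $\varphi$.

**Lemma 1.** *Let $Q:K_X\to K_X$ be a holomorphic differential operator, $f\in\mathcal O(X)$ and $u\in\mathcal T(X)$. Put $\rho=\sup_{\operatorname{supp}u}|f|$. Then*
$$\|Qu\|=\|Q^*u\|,\qquad \|Q(fu)\|\le \rho\,\|Qu\|,\qquad \|[Q,f]u\|\le2\rho\,\|Qu\|.$$

*Proof.* In a chart, write $Q=\sum b_\alpha\partial^\alpha$. Its formal adjoint is $Q^*=\sum(-\bar\partial)^\alpha\circ\bar b_\alpha$, which is antiholomorphic. Holomorphic and antiholomorphic operators commute. Hence $QQ^*=Q^*Q$, which gives the first identity.

Apply this identity to the holomorphic operator $Q\circ f$, whose adjoint is $\bar fQ^*$:
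$$\|Q(fu)\|=\|\bar fQ^*u\|\le \rho\,\|Q^*u\|=\rho\,\|Qu\|.$$
The last inequality follows because $\|fQu\|\le\rho\|Qu\|$. ∎

Fix $w_1,\dots,w_N\in\mathcal O(X)$ and let $Q$ have order at most $m$. Define
$$Q^{(0)}=Q,\qquad Q^{(\alpha+e_j)}=[Q^{(\alpha)},w_j].$$
These are holomorphic operators. They have order zero when $|\alpha|=m$ and vanish when $|\alpha|>m$. If all $|w_j|\le R$ on $\operatorname{supp}u$, then iterating Lemma 1 gives
$$\|Q^{(\alpha)}u\|\le(2R)^{|\alpha|}\|Qu\|.\tag{1}$$

For a smooth function $\chi$ of $w=(w_1,\dots,w_N)$ we have the Leibniz formula
$$Q(\chi(w)u)=\sum_{|\alpha|\le m}\frac{(\partial^\alpha\chi)(w)}{\alpha!}\,Q^{(\alpha)}u.\tag{2}$$
To check it at a point, replace $\chi$ by its Taylor polynomial in $w,\bar w$. Since $Q$ commutes with each $\bar w_j$, it suffices to treat monomials in $w$. For these, (2) follows by induction from $Q^{(\alpha)}w_j=w_jQ^{(\alpha)}+Q^{(\alpha+e_j)}$.

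**Proof of Theorem A(a).** Take $w=z$ and let $Q=\sum(-\partial)^\beta\circ a_\beta$ be the transpose of $P$. Then $Q^{(\alpha)}=(-1)^m\alpha!\,a_\alpha$. By (1),
$$\Bigl|\int a_\alpha g\,u\Bigr|\le\frac{(2R)^m}{\alpha!}\|g\|\,\|Qu\|\qquad(u\in C_c^\infty(X)).$$
By the Hahn–Banach and Riesz theorems there is $h\in L^2(X)$, with the stated bound, such that $\int h\,Qu=\int a_\alpha g\,u$ for all $u$. This says $Ph=a_\alpha g$. ∎

## 3. Stein manifolds

Let $X$ be connected and Stein, and fix a closed embedding $w:X\to\mathbb C^N$.

The bundle $\overline K_X$ has antiholomorphic transition functions, so $P$ acts on its distribution sections, the $(0,n)$-currents. These currents form the dual of $\mathcal T(X)$. The transpose of $P$ for this pairing is a holomorphic operator $Q:K_X\to K_X$ of order $m$.

It suffices to prove (b) and (d) for $(0,n)$-currents. Indeed, since $X$ is Stein, there are finitely many holomorphic sections $\omega_i$ of $K_X$ and $\theta_i$ of $K_X^{-1}$ with $\sum\theta_i\omega_i=1$. The maps
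$$h\mapsto(\bar\omega_ih)_i,\qquad (h_i)_i\mapsto\sum\bar\theta_ih_i$$
commute with $P$, are continuous on $L^2_{\rm loc}$, and compose to the identity.

For $|\alpha|=m$, the operator $Q^{(\alpha)}$ is a holomorphic function. The $dw_j$ span every cotangent space. Hence these functions all vanish at $x$ exactly when the principal symbol of $P$ is identically zero on $T_x^*X$.

**Proof of Theorem A(b), scalar case.** Choose $|\alpha|=m$ with $a=Q^{(\alpha)}\not\equiv0$. Choose holomorphic vector fields $V_1,\dots,V_r$ on $X$ spanning the tangent bundle near $\overline U$. Their conjugates act on smooth sections of $K_X$, and commute with $Q$ and with $a$.

Let $u\in\mathcal T(U)$ and let $\bar V^I$ be a product of these conjugate fields. Applying (1) to $\bar V^Iu$ gives
$$\|\bar V^I(au)\|\le C\|\bar V^IQu\|.$$
By ellipticity of $\bar\partial$, the norm $\sum_{|I|\le k}\|\bar V^Iv\|$ is equivalent to the Sobolev norm $\|v\|_{H^k}$ on $\mathcal T(U)$. Therefore
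$$\|au\|_{H^k}\le C_k\|Qu\|_{H^k}\qquad(k\ge0).$$

By Schwartz's division theorem [Sc], multiplication by a nonzero holomorphic function is surjective on distributions. Write $f=ag$. Since $\overline U$ is compact, there is $k$ such that
$$|\langle f,u\rangle|=|\langle g,au\rangle|\le C\|au\|_{H^k}\le C'\|Qu\|_{H^k}\qquad(u\in\mathcal T(U)).$$
By Hahn–Banach, the functional $Qu\mapsto\langle f,u\rangle$ extends to a current $h$ on $U$. It satisfies $Ph=f$. ∎

**Proof of Theorem A(d).** Let $L\subset U\Subset U'\Subset X$, with $U,U'$ open. We first show that every solution in $L^2(U)$ is an $L^2(L)$-limit of solutions in $L^2(U')$.

Let $v$ be an $L^2$ section of $K_X$ that vanishes off $L$ and annihilates all solutions in $L^2(U')$. By Hahn–Banach, it suffices to show that $v$ annihilates all solutions in $L^2(U)$.

The solutions in $L^2(U')$ form the annihilator of $Q\mathcal T(U')$. Thus $v=\lim Qu_j$ in $L^2$ for some $u_j\in\mathcal T(U')$. By (1), each sequence $Q^{(\alpha)}u_j$ converges in $L^2$, say to $v_\alpha$.

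For $\phi\in\mathcal O(X)$, apply (1) to $\bar\phi^{\,k}u_j$ and let $j\to\infty$. This gives
$$\|\bar\phi^{\,k}v_\alpha\|\le C\|\bar\phi^{\,k}v\|\le C\bigl(\sup\nolimits_L|\phi|\bigr)^k\|v\|,$$
with $C$ independent of $k$. Letting $k\to\infty$ shows that $v_\alpha=0$ almost everywhere on $\{|\phi|>\sup_L|\phi|\}$. Since $L$ is $\mathcal O(X)$-convex, $v_\alpha$ vanishes off $L$.

Choose $\chi\in C_c^\infty(\mathbb C^N)$ equal to $1$ near $w(L)$, with $\chi(w)$ supported in $U$. By (2), $Q(\chi(w)u_j)\to v$. Hence $v$ lies in the closure of $Q\mathcal T(U)$, so it annihilates all solutions in $L^2(U)$.

Now exhaust $X$ by $\mathcal O(X)$-convex compact sets $L=L_1\subset L_2\subset\cdots$, each in the interior of the next. Approximate a solution near $L_j$ by a solution near $L_{j+1}$, with error at most $2^{-j}\varepsilon$ in $L^2(L_j)$. The resulting sequence converges in $L^2_{\rm loc}(X)$ to a global solution. This proves the approximation statement.

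Under the hypothesis on the symbol, the functions $Q^{(\alpha)}$ with $|\alpha|=m$ have no common zero. Then (1) gives $\|u\|\le C_U\|Qu\|$ on $\mathcal T(U)$ for every $U\Subset X$. So for each $j$ there is an $L^2$ solution $h_j$ of $Ph_j=f$ near $L_j$. The difference $h_{j+1}-h_j$ solves the homogeneous equation near $L_j$. Subtracting global homogeneous solutions successively, we can arrange $\|h_{j+1}-h_j\|_{L^2(L_j)}\le2^{-j}$. The limit of the $h_j$ solves $Ph=f$ on $X$. ∎

## 4. Tempered distributions

The constant in (1) grows with the support of $u$. To remove this dependence, we apply Lemma 1 in both charts of $\mathbb P^1$ and absorb the cutoff errors with an antiholomorphic weight.

**Lemma 2.** *For each $m$ there are $k\in\mathbb N$ and $C>0$ such that every holomorphic operator $Q$ of order at most $m$ on $\mathbb C^n$ satisfies*
$$\|[Q,z_j]u\|\le C\,\|(1+|z_j|)^kQu\|\qquad(u\in C_c^\infty(\mathbb C^n)).$$

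*Proof.* Put $t=z_j$, and put $w=1/t$ on $\{t\neq0\}$. Let $Q_l$ and $\widetilde Q_l$ be the $l$-fold commutators of $Q$ with $t$ and with $w$, respectively. Set
$$F=\sum_{l=0}^m|Q_lu|,\qquad \widetilde F=\sum_{l=0}^m|\widetilde Q_lu|.$$
Until $k$ is fixed at the end, $C$ denotes constants depending only on $m$.

For any smooth function $g$ of $t\ne0$, formula (2) gives
$$\sum_l\frac{\partial_t^lg}{l!}\,Q_lu=Q(gu)=\sum_l\frac{\partial_w^lg}{l!}\,\widetilde Q_lu.$$
Use $\partial_w=-t^2\partial_t$ and compare the coefficients of $\partial_t^lg$. For $l\ge1$, this expresses $Q_l$ as a linear combination, with universal constants, of the operators $t^{l+i}\widetilde Q_i$ with $l\le i\le m$. The same holds with $t$ and $w$ exchanged. Hence
$$F\le C|t|^{2m}\widetilde F\quad(|t|\ge1),\qquad \widetilde F\le CF\quad(\tfrac13\le|t|\le\tfrac12).\tag{3}$$

Choose a smooth $\chi(t)$ equal to $1$ for $|t|\le2$ and to $0$ for $|t|\ge3$. Apply (1), for the function $t$, to $\chi u$. Expanding $Q(\chi u)$ by (2) gives
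$$\|F\|_{L^2(|t|<2)}\le C\|Qu\|+C\|F\|_{L^2(|t|\ge2)}.\tag{4}$$

Next choose a smooth $\psi(t)$ equal to $1$ for $|t|\ge\frac12$ and to $0$ for $|t|\le\frac13$. On the manifold $\{t\ne0\}$, apply (1), for the function $w$, to $\bar t^{\,k}\psi u$. We have $|w|\le3$ on its support, and $\bar t^{\,k}$ commutes with every holomorphic operator. Using (2) and (3),
$$\bigl\||t|^k\widetilde F\bigr\|_{L^2(|t|>1/2)}\le C\bigl\||t|^kQu\bigr\|+C\,2^{-k}\|F\|_{L^2(1/3\le|t|\le1/2)}.$$
For $k\ge2m$, the first inequality in (3) now yields
$$\|F\|_{L^2(|t|\ge2)}\le C\bigl\||t|^kQu\bigr\|+C\,2^{-k}\|F\|_{L^2(|t|<2)}.\tag{5}$$

Insert (5) into (4). The constants do not depend on $k$, so for $k$ large the last term is absorbed on the left. This bounds $\|F\|_{L^2(|t|<2)}$ by $C\|(1+|t|)^kQu\|$. Then (5) gives the same bound on $\{|t|\ge2\}$. Finally, $|[Q,t]u|\le F$. ∎

**Proof of Theorem A(c), scalar case.** Let $Q$ be the transpose of $P$, and take $w=z$. Choose $|\alpha|=m$ such that $a=Q^{(\alpha)}$ is a nonzero polynomial. Write $\langle z\rangle=(1+|z|^2)^{1/2}$.

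Applying Lemma 2 to $\bar z^\beta u$ for all $|\beta|\le r$ gives
$$\|\langle z\rangle^r[Q,z_j]u\|\le C_r\|\langle z\rangle^{r+k}Qu\|.$$
The same holds with any $Q^{(\beta)}$ in place of $Q$. Iterate $m$ times and then replace $u$ by $\bar\partial^\gamma u$:
$$\|\langle z\rangle^r\bar\partial^\gamma(au)\|\le C_r'\,\|\langle z\rangle^{r+mk}\bar\partial^\gamma Qu\|.\tag{6}$$

The seminorms $\|\langle z\rangle^r\bar\partial^\gamma v\|$ define the topology of $\mathcal S(\mathbb C^n)$. Indeed, any polynomial differential operator on $\mathbb R^{2n}$ is a sum of products $BE$, with $B$ holomorphic and $E$ antiholomorphic. By Lemma 1, $\|BEv\|=\|B^*Ev\|$, and $B^*E$ is antiholomorphic with polynomial coefficients.

Thus, by (6), for every continuous seminorm $p$ on $\mathcal S$ there is another one, $q$, with $p(au)\le q(Qu)$ for all $u\in C_c^\infty$.

Let $f\in\mathcal S'$. Multiplication by a nonzero polynomial is surjective on $\mathcal S'$ [H2], so $f=ag$ with $g\in\mathcal S'$. Then
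$$|\langle f,u\rangle|=|\langle g,au\rangle|\le q(Qu)$$
for some continuous seminorm $q$. Hahn–Banach gives $h\in\mathcal S'$ with $Ph=f$. ∎

**Proof of Theorem A for matrices.** Let $D$ be $A_n$, or the ring of holomorphic operators of finite order on the connected Stein manifold $X$.

In both cases $D$ is a left and right Ore domain. It is a domain because principal symbols multiply. The operators of order at most $k$ form a module $F_k$ of rank $\binom{n+k}{n}$ over the ring of functions, on either side. For nonzero $P_1,P_2\in F_m$, the map
$$F_k\oplus F_k\to F_{k+m},\qquad (B_1,B_2)\mapsto P_1B_1-P_2B_2,$$
therefore has a nonzero kernel for large $k$. This is the right Ore condition, and the left one is proved in the same way.

If the matrix $P$ has no compatibility conditions, its rows are left linearly independent over the skew field of fractions of $D$. So $P$ has a right inverse over that field. Clearing denominators on the right gives
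$$PG=P_0\cdot\mathrm{Id}$$
for a matrix $G$ over $D$ and a nonzero $P_0\in D$. Solve $P_0v=f$ componentwise by the scalar case, and put $h=Gv$. ∎

## 5. Vanishing of Ext

Let $(D,\mathcal Y)$ be as in Theorem B. By Theorem A, $\mathcal Y$ is *divisible*: $P\mathcal Y=\mathcal Y$ for every nonzero $P\in D$.

We use the following standard facts ([Bj, Chs. 2–3], [K2, Ch. 2]). The ring $D$ is a Noetherian domain of global dimension $n$. Every finitely generated module has a largest holonomic submodule. If this submodule is zero, then $\operatorname{Ext}^n_D(M,D)=0$, and hence $\operatorname{pd}M\le n-1$.

**Lemma 3.** *If $M$ is finitely generated and $j\ge\max(1,\operatorname{pd}M)$, then $\operatorname{Ext}^j_D(M,\mathcal Y)=0$.*

*Proof.* Resolve $M$ by finitely generated projective modules, in length at most $j$. Right exactness of the tensor product gives
$$\operatorname{Ext}^j_D(M,Y)\simeq N\otimes_DY,\qquad N=\operatorname{Ext}^j_D(M,D),$$
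for every left module $Y$.

Take $Y$ to be the skew field of fractions of $D$, which is an injective $D$-module. Then $N\otimes_DY=0$, so $N$ is a torsion right module.

Given $\nu\in N$ and $y\in\mathcal Y$, choose $P\ne0$ with $\nu P=0$, and write $y=Py'$. Then $\nu\otimes y=\nu P\otimes y'=0$. Hence $N\otimes_D\mathcal Y=0$. ∎

**Lemma 4.** *If $M$ is holonomic, then $\operatorname{Ext}^j_D(M,\mathcal Y)=0$ for $j>0$.*

*Proof.* For stalks this is Theorem K. We deduce the tempered case from it.

Let $Z=\mathbb P^n$, let $H$ be the hyperplane at infinity, and let $\iota:\mathbb C^n\to Z$ be the inclusion. Put $\mathfrak{Db}^{t}=\mathfrak{Db}_Z/\Gamma_H\mathfrak{Db}_Z$. This is a fine sheaf, and its global sections are $\mathcal S'(\mathbb C^n)$.

A local equation of $H$ acts surjectively on $\mathfrak{Db}_Z$, and its powers annihilate exactly the germs supported on $H$. The same holds for its conjugate. Therefore
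$$\mathfrak{Db}^t\simeq\mathcal O_Z(*H)\otimes_{\mathcal O_Z}\mathfrak{Db}_Z\simeq\mathcal O_{\overline Z}(*H)\otimes_{\mathcal O_{\overline Z}}\mathfrak{Db}_Z.$$

The module $\mathcal M=(\iota_*M)^{\rm an}$ is holonomic and equals $\mathcal M(*H)$. A resolution of $M$ by finite free $A_n$-modules induces a resolution of $\mathcal M$ by finite free $\mathcal D_Z(*H)$-modules. Since $\mathfrak{Db}^t$ is fine,
$$R\operatorname{Hom}_{A_n}(M,\mathcal S')\simeq R\Gamma\bigl(Z,R\mathcal Hom_{\mathcal D_Z}(\mathcal M,\mathfrak{Db}^t)\bigr).$$
The sheaf $\mathcal O_{\overline Z}(*H)$ is flat over $\mathcal O_{\overline Z}$. By Theorem K, the right side is therefore $R\Gamma(\overline Z,C_Z(\mathcal M)(*H))$.

Every holonomic module has a global good filtration [Ma3]. So $C_Z(\mathcal M)$ is an increasing union of coherent $\mathcal O_{\overline Z}$-modules $\mathcal G$. Each $\mathcal G(*H)=\varinjlim_k\mathcal G(kH)$ has no higher cohomology, by Serre vanishing. Cohomology on a compact space commutes with filtered colimits, so $C_Z(\mathcal M)(*H)$ has none either. ∎

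**Proof of Theorem B(a).** Lemma 3 covers $j\ge\max(1,\operatorname{pd}M)$.

Suppose $j\ge\max(1,n-1)$, and let $M_0$ be the largest holonomic submodule of $M$. Holonomic modules are closed under extensions, so $M/M_0$ has no nonzero holonomic submodule. Hence $\operatorname{pd}(M/M_0)\le n-1$. In the exact sequence
$$\operatorname{Ext}^j(M/M_0,\mathcal Y)\to\operatorname{Ext}^j(M,\mathcal Y)\to\operatorname{Ext}^j(M_0,\mathcal Y),$$
the first term vanishes by Lemma 3 and the last by Lemma 4. ∎

## 6. Surfaces

**Proof of Theorem B(b).** Let $n=2$. By part (a), all higher Ext groups of finitely generated modules vanish. Baer's criterion shows that $\mathcal Y$ is injective. For coherent modules the sheaves $\mathcal Ext^j$ are computed on stalks, so $C_X$ is exact.

*Faithfulness of $C_X$.* Since $C_X$ is exact, it suffices to show that $C_X(\mathcal M)=0$ forces $\mathcal M=0$. If $C_X(\mathcal M)=0$, then $R\mathcal Hom(\mathcal M,\mathfrak{Db}_X)=0$. The Dolbeault resolution of $\mathcal O_X$ by currents is $\mathcal D_X$-linear, and its terms are locally finite sums of copies of $\mathfrak{Db}_X$. Hence $R\mathcal Hom(\mathcal M,\mathcal O_X)=0$. The microsupport of this complex equals the characteristic variety of $\mathcal M$ [KS, Thm. 10.1.1]. So $\mathcal M=0$.

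*The cogenerator property.* Since $\mathcal S'$ is injective, it suffices to show that $\operatorname{Hom}(M,\mathcal S')\ne0$ for every finitely generated $M\ne0$. Suppose not. Then $R\operatorname{Hom}(M,\mathcal S')=0$.

Fix $b\in\mathbb C^2$. Multiplication by $\bar z_1-\bar b_1$ is surjective on $\mathcal S'(\mathbb C^2)$, with kernel $\mathbb C[\partial_1]\delta_{b_1}\otimes\mathcal S'(\mathbb C)$. On this kernel, multiplication by $\bar z_2-\bar b_2$ is surjective, with kernel
$$\Delta_b=\mathbb C[\partial_1,\partial_2]\delta_b\simeq A_2\otimes_{\mathbb C[z]}\mathbb C_b.$$
Both multiplications are $A_2$-linear, so $R\operatorname{Hom}(M,\Delta_b)=0$.

Put $N^\bullet=R\operatorname{Hom}(M,A_2)$. This is a bounded complex with finitely generated cohomology, and it is nonzero by biduality. We have shown that
$$N^\bullet\otimes^L_{\mathbb C[z]}\mathbb C_b=0\qquad\text{for all }b.\tag{7}$$

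Let $W\ne\emptyset$ be the union of the supports of the modules $H^i(N^\bullet)$. Restrict to an affine open set in which $W$ is nonempty, smooth and irreducible. By Kashiwara's equivalence [HTT, §1.6], each $H^i(N^\bullet)$ is the direct image of a coherent $\mathcal D_W$-module. By generic freeness, applied to the associated graded modules, we may shrink the open set so that all these modules are free over $\mathcal O_W$, possibly of infinite rank.

For $b\in W$, the groups $\operatorname{Tor}^{\mathbb C[z]}_p(H^i(N^\bullet),\mathbb C_b)$ then vanish unless $p=\operatorname{codim}W$. In that degree they are the fibres of the free modules, so at least one is nonzero. The hyper-Tor spectral sequence degenerates, contradicting (7). ∎

**Proof of Corollary C.** Let $P$ have $r$ columns, and let $J\subset A_2^r$ be the left module generated by its rows.

The condition in (1) is clearly necessary. If it holds, sending the $i$-th row to $f_i$ defines a homomorphism $J\to\mathcal S'$. By injectivity it extends to $A_2^r$. The images of the basis vectors solve $Ph=f$.

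In (2), every $q\in J$ annihilates all solutions. If $q\notin J$, its class generates a nonzero submodule of $A_2^r/J$. This submodule has a nonzero homomorphism to $\mathcal S'$, which extends to $A_2^r/J$. The extension is a tempered solution of $Ph=0$ with $qh\neq0$. ∎

## 7. The relative functor

The functor of [MS] is
$$C^S(\mathcal M)=R\mathcal Hom_{\mathcal D_{X\times S/S}}(\mathcal M,\mathfrak{Db}_{X\times S/S}),$$
where $\mathfrak{Db}_{X\times S/S}$ consists of the distributions that are holomorphic in the parameter $s\in S$. It is studied there for regular holonomic $\mathcal M$.

**Corollary 5.** *Let $X$ and $S$ be curves. For every coherent $\mathcal D_{X\times S/S}$-module $\mathcal M$, regular or not,*
$$\mathcal Ext^j_{\mathcal D_{X\times S/S}}(\mathcal M,\mathfrak{Db}_{X\times S})=0\qquad(j>0).$$
*Locally, $C^S(\mathcal M)$ is the two-term complex given by $\bar\partial_s$ acting on $\mathcal Hom(\mathcal M,\mathfrak{Db}_{X\times S})$.*

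*Proof.* The sheaf $\mathcal D_{X\times S}$ is flat over $\mathcal D_{X\times S/S}$, so the vanishing follows from Theorem B by extension of scalars. The second statement follows because $\bar\partial_s$ is surjective on $\mathfrak{Db}_{X\times S}$, with kernel $\mathfrak{Db}_{X\times S/S}$. ∎

For irregular families one cannot require the solutions to be holomorphic in $s$, as the next example shows.

**Example 6.** The operator $P=x^2\partial_x+s$ defines a strict relative holonomic module. Let $\mathcal R$ be the stalk of $\mathfrak{Db}_{X\times S/S}$ at $(0,s_0)$, with $s_0\ne0$. We claim that $P$ is injective but not surjective on $\mathcal R$.

Suppose $u\in\mathcal R$ and $Pu=0$. On $x\neq0$ put $h=e^{\bar s/\bar x-s/x}u$. Then
$$\partial_xh=0,\qquad \bar\partial_sh=h/\bar x.$$
The exponential has modulus one, and its derivatives grow at most like powers of $1/|x|$. Since $u$ has finite order, $h$ has a Laurent expansion $\sum_kh_k(s)\bar x^k$ with distribution coefficients, and $h_k=0$ for $k\ll0$. The second equation gives $h_{k+1}=\bar\partial_sh_k$, so $h=0$.

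Thus $u$ is supported on $x=0$, and some power of $x^2\partial_x$ annihilates it. But $x^2\partial_xu=-su$ and $s$ is invertible. Hence $u=0$.

If $P$ were also surjective on $\mathcal R$, it would be bijective on $\mathcal R/(s-s_0)\mathcal R\simeq\mathfrak{Db}_{X,0}$ (see the appendix of [MS] for this isomorphism). This is false, since $x^2\partial_x+s_0$ annihilates the bounded function $e^{s_0/x-\bar s_0/\bar x}$.

So regularity cannot simply be dropped from the main theorem of [MS]. By Theorem A, solvability is restored once arbitrary distributions in the parameter are allowed.
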